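\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{problem}{Problem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bE}{{\mathbf E}}
\newcommand{\bP}{{\mathbf P}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\eps}{\epsilon}

\title{The Long-Time Tail of the Velocity Autocorrelation\\ for Random Lorentz Gases}
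\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the velocity autocorrelation of a planar random Lorentz gas with finite horizon and independent cells has a long-time tail. After rescaling, it converges to $-\Gamma t^{-2}$ in the sense of distributions. The density of the scatterers and the strength of the disorder are fixed, and neither has to be small. The amplitude $\Gamma$ has the form predicted by mode coupling theory, and it is nonzero whenever the conductivity of the medium depends on its composition.

In particular, the mean square displacement, averaged in the sense of Abel, differs from that of Brownian motion by a logarithmic term.
\end{abstract}

\section{Introduction}

The Lorentz gas, in which a point particle bounces elastically off fixed convex scatterers, is the basic deterministic model of diffusion. For a planar periodic array with finite horizon, the resemblance to Brownian motion is very close. Bunimovich \& Sinai~\cite{BS81} proved the weak invariance principle, Melbourne \& Nicol~\cite{MN} proved that almost every trajectory shadows a two-dimensional Brownian path, and H\"older observables of the flow decorrelate exponentially fast~\cite{BDL}.

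For disordered scatterers, something different has been expected for more than fifty years. Following the discovery of slowly decaying correlations in fluids~\cite{AW}, Ernst \& Weyland~\cite{EW} predicted that the velocity autocorrelation of a random Lorentz gas in dimension $d$ is negative for large $t$ and of order $t^{-d/2-1}$. Ernst, Machta, Dorfman \& van Beijeren~\cite{EMDB} used mode coupling theory to express the amplitude of this {\em long-time tail} through the spatial fluctuations of the conductivity. See~\cite{Dettmann,HF} for a survey and for simulations. In this paper we establish the tail for $d=2$.

To our knowledge, a long-time tail has not previously been proved for any billiard at fixed density. The rigorous literature on nonperiodic Lorentz gases concerns ergodic properties~\cite{Lenci03,Lenci06,CL}, local perturbations of periodic arrays~\cite{DSV}, low density limits~\cite{LT}, and modified dynamics~\cite{AL}; see the recent survey~\cite{DL}. The tail is a correction to the diffusive behaviour, and an invariance principle does not detect it.

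\subsection{Statement of the main results}

\begin{defn} \label{def-gas}
Fix $\kappa>0$. A {\em table} is a family of compact convex scatterers in $\R^2$ such that
\begin{itemize}
\item[(a)] the curvatures of the boundaries lie in $[\kappa,\kappa^{-1}]$, and their derivatives have supremum norm and Lipschitz constant at most $\kappa^{-1}$;
\item[(b)] distinct scatterers are at distance at least $\kappa$;
\item[(c)] (finite horizon) every segment of length $\kappa^{-1}$ passes through the centre of a disk of radius $\kappa$ contained in a scatterer.
\end{itemize}
Let $\omega=(\omega_y)_{y\in\Z^2}$ have law $\PP=\nu^{\Z^2}$, where $\nu$ is a probability measure on a standard Borel space. A {\em random Lorentz gas} is a measurable rule assigning a table to every $\omega$, which commutes with translations by $\Z^2$, and for which the scatterers meeting $[0,1]^2$ depend only on a fixed finite set of coordinates $\omega_y$.
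\end{defn}

For example, one can start from a periodic array and displace, deform, add or remove scatterers independently in each cell, as long as (a)--(c) hold. This is the ensemble considered by Lenci~\cite{Lenci06}.

Let $q(t)$ and $v(t)$ be the position and velocity of a particle moving at unit speed. We write $\langle\,\cdot\,\rangle$ for the equilibrium average, that is, the integral against the normalised measure $d\PP\,dq(0)\,dv(0)$ with $q(0)\in[0,1]^2$ outside the scatterers. The {\em velocity autocorrelation} is the matrix
\[
\cC(t)=\langle v(0)v(t)^T\rangle .
\]
It is symmetric by time reversal. Let $\mathfrak f$ denote the mean fraction of the plane that is free of scatterers.

\paragraph{The long-time tail}
A smooth function on $[0,\infty)$ is called {\em rapidly decaying} if it and each of its derivatives decay exponentially.

\begin{thm} \label{thm-main}
For every random Lorentz gas, the diffusion matrix
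\[
D=\lim_{t\to\infty}\tfrac1{2t}\langle (q(t)-q(0))(q(t)-q(0))^T\rangle
\]
exists and is positive definite. Moreover, there is a positive semidefinite matrix $\Gamma$ such that
\[
\lim_{s\to0^+}\int_0^\infty g(t)\,s^{-2}\cC(t/s)\,dt=-\Gamma\int_0^\infty g(t)\,t^{-2}\,dt
\]
for all rapidly decaying $g$ with $g(0)=g'(0)=g''(0)=0$, and in particular for all $g\in C_c^\infty(0,\infty)$.
\end{thm}

The amplitude is
\begin{align} \label{eq-Gamma}
\Gamma=\frac{\E[\xi^TK_{\rm sym}^{-1}\,\xi]}{8\pi\sqrt{\det K_{\rm sym}}},
\end{align}
where $K_{\rm sym}=2\pi\mathfrak fD$ is the {\em conductivity}. The random matrix $\xi$, defined in~\eqref{eq-xi}, is the contribution of one cell to the fluctuations of the conductivity.

\paragraph{Nondegeneracy}
Periodic gases are included in Theorem~\ref{thm-main}, with $\Gamma=0$. The next result shows that a random gas can have $\Gamma=0$ only under a strong coincidence. We keep the rule in Definition~\ref{def-gas} fixed and vary $\nu$.

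\begin{thm} \label{thm-nondeg}
If $\Gamma(\nu)=0$, then $\mathfrak f(\nu')D(\nu')=\mathfrak f(\nu)D(\nu)$ for every probability measure $\nu'\ll\nu$.

In particular, if there are two types of cell and the two pure periodic gases have different conductivities, then $\operatorname{tr}\Gamma>0$ at every concentration $p\in(0,1)$.
\end{thm}

\paragraph{An explicit example}
Let $\cT$ be a $\Z^2$-periodic table, and let $\cT_0,\cT_1$ be its copies scaled by $1/N$ and $1/(2N)$. Tile the plane $\Z^2$-periodically by convex hexagons and colour these $0$ or $1$ independently. Keep a scatterer of $\cT_i$ if all hexagons within distance $1/N$ of it have colour $i$. The edges of the tiling contain no long segment, so for large $N$ this is a random Lorentz gas. By scaling, $\cT_1$ has half the conductivity of $\cT_0$. Hence the tail is present at every concentration $p\in(0,1)$.

\begin{rmk}
Theorem~\ref{thm-main} gives $\cC(t)\sim-\Gamma t^{-2}$ after smoothing over a window $[t,(1+\eps)t]$, for any fixed $\eps>0$. We do not prove the pointwise asymptotics, and Poisson distributed scatterers are excluded by (b) and (c). See Section~\ref{sec-open}.
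\end{rmk}

\subsection{Consequences of the long-time tail}

\begin{prop} \label{prop-cons}
For every random Lorentz gas the following hold as $s\to0^+$.

\vspace{1ex}
\noindent$\bullet$ {\bf Frequency-dependent diffusion matrix}
\[
\hat\cC(s)=\int_0^\infty e^{-st}\cC(t)\,dt=D+\Gamma s\log\tfrac1s+o(s\log\tfrac1s).
\]

\noindent$\bullet$ {\bf Logarithmic correction to the mean square displacement}
\[
\int_0^\infty se^{-st}\bigl\{\langle|q(t)-q(0)|^2\rangle-2t\operatorname{tr}D\bigr\}\,dt=2\operatorname{tr}\Gamma\,\log\tfrac1s+o(\log\tfrac1s).
\]

\noindent$\bullet$ {\bf Slow decay of correlations} If $\Gamma\neq0$, then $\int_0^\infty t|\cC(t)|\,dt=\infty$.
\end{prop}

\begin{proof}
Taking $g(t)=t^3e^{-t}$ gives $s^2\hat\cC'''(s)\to\Gamma$. Integrate three times. The Laplace transform of $\langle (q(t)-q(0))(q(t)-q(0))^T\rangle$ is $2s^{-2}\hat\cC(s)$, which gives $\hat\cC(0+)=D$ and the second statement. If $\Gamma\ne0$ then $\hat\cC'$ is unbounded, which gives the third.
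\end{proof}

We now describe the method and its sources. The tail is far smaller than the errors made in a blocking argument, so we need an exact description of the dynamics. We show that the sequence of scatterers visited is a concatenation of excursions of a Markov chain on $\Z^2$. The construction adapts Young's towers~\cite{Young98} and the magnets of Chernov \& Dolgopyat~\cite{CD,CM}. Exact Markov representations of compact hyperbolic systems were used by Korepanov~\cite{Korepanov}.

The chain is not reversible. However, the billiard carries equal flux in both directions between any two scatterers, and this puts the generator of the chain in divergence form. Related structures for random walks appear in~\cite{Toth86,DK}.

The chain is then analysed by methods from quantitative homogenisation. The combination of a variance inequality with Meyers' estimate goes back to Naddaf \& Spencer and to Gloria \& Otto~\cite{GO}. Our moment bound is close to that of~\cite{MaO}, and estimates in mixed norms are used in~\cite{DO}. For reversible walks among random conductances, the upper bound of the order of the tail is in~\cite{GNO}, and the fluctuations that determine its amplitude are studied in~\cite{BSW,MoO,DGO}. We give complete proofs, since our operators are neither symmetric nor local. Finally, time reversal of the billiard identifies the smoothed autocorrelation with minus the variance, over tables, of a mean displacement. This accounts for the sign of the tail.

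In Section~\ref{sec-walk}, we compute that variance for random walks satisfying certain hypotheses. In Section~\ref{sec-renewal}, we construct the chain and verify the hypotheses. In Section~\ref{sec-flow}, we return to the flow, prove Theorems~\ref{thm-main} and~\ref{thm-nondeg}, and list some open problems. Appendix~\ref{sec-access} supplies the replacement for mixing that is needed on an infinite table.

Throughout, $C,c>0$ and $\theta\in(0,1)$ denote constants that do not depend on the table and may change from line to line.

\section{A variance formula for random walks in divergence form}
\label{sec-walk}

\subsection{Statement of the formula}

We write $\nabla f(z)=(f(z+e_i)-f(z))_{i=1,2}$, and $(\cdot,\cdot)$ for the inner product of $\ell^2(\Z^2)$. A random field is {\em stationary} if it commutes with translations of $\omega$. In that case $\|f\|_p$ and $\E f$ refer to $f(0)$.

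Suppose that for every $\omega$ we have a Markov kernel $P$ on $\Z^2$ and weights $\rho$, both commuting with translations, such that
\begin{align} \label{eq-H1}
c\le\rho\le C,\quad \rho P=\rho,\quad P(z,z')\le Ce^{-c|z-z'|},\quad P(z,z')\ge c\ \text{ if }|z-z'|=1.
\end{align}
We assume that the generator has divergence form,
\begin{align} \label{eq-H2}
L:=\rho(I-P)=\nabla^*A\nabla,\qquad |A(z,z')|\le Ce^{-c|z-z'|},
\end{align}
where $A$ is a kernel of $2\times2$ matrices commuting with translations. We assume that for every $\nu$, and every $f$ with stationary square integrable gradient,
\begin{align} \label{eq-H3}
\E[\nabla f\cdot A\nabla f]=\tfrac12\E\sum_z\rho(0)P(0,z)(f(z)-f(0))^2 .
\end{align}
Finally, if $\omega,\omega'$ agree within distance $R$ of $z$, we require that
\begin{align} \label{eq-H4}
|\rho(z)-\rho'(z)|+e^{c|z-z'|}|A(z,z')-A'(z,z')|\le Ce^{-cR}\quad\text{for all }z'.
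\end{align}
A prime always indicates evaluation at $\omega'$. The reversed chain satisfies the same hypotheses with $A^*$ in place of $A$. Put $\bar\rho=\E\rho$.

Corollary~\ref{cor-corr} below provides a stationary matrix field $E$, with mean $I$ and all moments finite, whose columns are gradients and which satisfies $\nabla^*AE=0$. Let $\tilde E$ be the corresponding field for $A^*$. The effective conductivity is
\[
K=\E[AE]=\E[\tilde E^TAE]=\E[A^*\tilde E]^T .
\]
By~\eqref{eq-H1} and~\eqref{eq-H3}, its symmetric part $K_{\rm sym}$ is positive definite. Let $\omega^y$ be $\omega$ with $\omega_y$ replaced by an independent copy, and let $\cF_y=\sigma\{\omega_x;x\le y\}$ for the lexicographic order. For $\omega,\omega'$ differing at finitely many sites, define
\begin{align} \label{eq-xi}
\Theta(\omega,\omega')=\sum_z\tilde E(z)^T\bigl((A-A')E'\bigr)(z),\qquad
\xi=\E[\Theta(\omega,\omega^0)|\cF_0].
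\end{align}
Define $\Gamma$ by~\eqref{eq-Gamma}.

Fix a unit vector $e$ and let $d(z)=\sum_{z'}P(z,z')\,e\cdot(z'-z)$ be the local drift. Let $\Psi$ be the space of rapidly decaying functions with $\psi(0)=0$, extended by zero to $t<0$. For $\psi\in\Psi$, the smoothed mean displacement is the stationary field
\[
W_\lambda^\psi=\sum_{k\ge0}\psi(\lambda k)P^kd .
\]

\begin{thm} \label{thm-walk}
Assume~\eqref{eq-H1}--\eqref{eq-H4}, and let $\lambda\to0^+$.
\begin{itemize}
\item[(a)] $W_\lambda^\psi$ is bounded in $L^q$ for some $q>2$. For each $p<\infty$ there is $c_p>0$ such that $\|\nabla W^\psi_\lambda\|_p=O(\lambda^{c_p})$.
\item[(b)] $\E[W_\lambda^{\psi_1}W_\lambda^{\psi_2}]\to e\cdot\Gamma e\int_0^\infty(\psi_1*\psi_2)(t)\,t^{-2}\,dt$.
\item[(c)] If $\Gamma(\nu)=0$, then $K(\nu')=K(\nu)$ for all $\nu'\ll\nu$.
\end{itemize}
\end{thm}

\subsection{Preliminaries}

For $\lambda\in[0,\frac12]$ set $\nabla_\lambda f=(\sqrt\lambda f,\nabla f)$. Extend $A$ to fields with three components by letting it multiply the first component by $\rho$. Then $\lambda\rho+L=\nabla_\lambda^*A\nabla_\lambda$. Since $(f,Lf)=\frac12\sum\rho(z)P(z,z')(f(z')-f(z))^2$, we have
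\[
(\nabla_\lambda f,A\nabla_\lambda f)\ge c\|\nabla_\lambda f\|_{\ell^2}^2 .
\]
Let $H_\lambda$ be the orthogonal projection of $\ell^2$ onto the closure of the range of $\nabla_\lambda$. Let $R_\lambda B$ be the unique element of the range of $H_\lambda$ with $H_\lambda AR_\lambda B=H_\lambda B$. For $\lambda>0$, $R_\lambda=\nabla_\lambda(\lambda\rho+L)^{-1}\nabla_\lambda^*$. We write $\ell^rL^q$ for $\ell^r(\Z^2;L^q(\PP))$.

\begin{lemma} \label{lem-Meyers}
The operators $R_\lambda$ and $R_\lambda^*$ are bounded, uniformly in $\lambda$ and $\omega$, on $\ell^2$ with weight $(1+|z|)^\alpha$ for small $\alpha\ge0$. They are bounded uniformly in $\lambda$ on $\ell^rL^q$ for $r,q$ near $2$.
\end{lemma}

\begin{proof}
For a small fixed $t>0$, the operator $S=H_\lambda(I-tA)H_\lambda$ has norm at most $1-c$ on $\ell^2$, and $R_\lambda=t\sum_{n\ge0}S^nH_\lambda$. The $H_\lambda$ are Calder\'on--Zygmund operators, uniformly in $\lambda$. Hence $S$ is bounded on $\ell^rL^q$ for $1<r,q<\infty$, and on $\ell^2$ with the Muckenhoupt weight $1+|z|$ (see~\cite{GR}). By interpolation, $S$ has norm at most $1-c/2$ on the spaces in the statement.
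\end{proof}

Let $g_\lambda=(\lambda\rho+L^*)^{-1}\delta_0$. Then $\nabla_\lambda g_\lambda=R_\lambda^*h_\lambda$, where $h_\lambda=\nabla_\lambda(\lambda+\nabla^*\nabla)^{-1}\delta_0$. The usual bounds for the lattice Green function give
\begin{align} \label{eq-h}
|h_\lambda(z)|\le C(1+|z|)^{-1}e^{-c\sqrt\lambda|z|},\qquad |\nabla h_\lambda(z)|\le C(1+|z|)^{-2}.
\end{align}

For $F\in L^2(\R^2)$, let $F_N(z)$ be $N^{-1}$ times the mean of $F$ over $(z+[0,1]^2)/N$. Thus $\|F_N\|_{\ell^2}\le\|F\|_{L^2}$.

\begin{lemma} \label{lem-osc}
Let $\zeta=(\zeta_0,\zeta_1)$, with $\zeta_0$ scalar and $\zeta_1$ a vector, be a stationary $L^2$ field of mean zero. Let $F\in L^2(\R^2)$, $N\to\infty$ and $\lambda\in\{0,N^{-2}\}$. If $\nabla^*\zeta_1=0$, then $H_\lambda(\zeta F_N)\to0$ in $\ell^2L^2$. If $\zeta_0=0$ and $\zeta_1$ is a gradient, then $(I-H_\lambda)(\zeta F_N)\to0$ in $\ell^2L^2$.
\end{lemma}

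\begin{proof}
Let $\varsigma$ be the matrix spectral measure of $\zeta$. By ergodicity it has no atom at $0$. The squared norm of $H_\lambda(\zeta F_N)$ is a constant multiple of
$\iint\operatorname{tr}\bigl(\hat H_\lambda(k+k')\varsigma(dk)\bigr)|\hat F_N(k')|^2dk'$.
The measures $|\hat F_N|^2dk'$ concentrate at $0$, and $\hat H_\lambda(k+k')\to\hat H_0(k)$ as $(\lambda,k')\to0$ for $k\ne0$. In the first case $\hat H_0\,\varsigma=0$, and dominated convergence applies. In the second case use $(I-\hat H_0)\varsigma=0$.
\end{proof}

We also use that $A(\zeta F_N)-(A\zeta)F_N\to0$ in $\ell^2L^2$ for any stationary $\zeta\in L^2$. This is clear for $F\in C_c^\infty$, and the general case follows by density.

\subsection{Moment estimates}

Define the bounded stationary fields
\[
u_\lambda=(\lambda+I-P)^{-1}d,\qquad w_\lambda=-\lambda\partial_\lambda u_\lambda=\lambda(\lambda+I-P)^{-1}u_\lambda .
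\]
For any field $f$, write $f^\sharp(y)=\sum_ze^{-c|z-y|}|f(z)|$ with $c$ small.

\begin{prop} \label{prop-mom}
For all $p<\infty$ and $\eps>0$,
\[
\|\nabla_\lambda u_\lambda\|_p\le C_p,\qquad \|u_\lambda\|_p+\|w_\lambda\|_p\le C_{p,\eps}\lambda^{-\eps},\qquad \|\nabla_\lambda w_\lambda\|_p\le C_p\lambda^{c_p}.
\]
\end{prop}

\begin{proof}
The field $b=(0,e)+\nabla_\lambda u_\lambda$ satisfies $\nabla_\lambda^*Ab=0$. Multiplying by $u_\lambda$ and using~\eqref{eq-H3} gives $\|b\|_2\le C$. Bounded solutions of $(\lambda\rho+L)f=h$ are unique. So if $\omega,\omega'$ differ at finitely many sites, then
\begin{align} \label{eq-diff}
b-b'=-R_\lambda(A-A')b',\qquad u_\lambda(0)-u'_\lambda(0)=-(\nabla_\lambda g_\lambda,(A-A')b').
\end{align}
If they differ only at $y$, then~\eqref{eq-H4} and~\eqref{eq-diff}, with $\omega$ and $\omega'$ interchanged, give $b'^\sharp(y)\le Cb^\sharp(y)$. Hence the oscillation of $b(0)$ in the variable $\omega_y$ satisfies
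\[
\operatorname{osc}_yb(0)\le CG^\sharp(y)b^\sharp(y),\qquad G(z)=|R_\lambda(0,z)| .
\]
By Lemma~\ref{lem-Meyers}, $\sum_y(1+|y|)^\alpha G^\sharp(y)^2\le C$.

For functions of independent variables and $p\ge2$, we have the inequality
$\|F-\E F\|_p\le C_p\|(\sum_y(\operatorname{osc}_yF)^2)^{1/2}\|_p$ of~\cite{BBLM}. Apply it conditionally on $\mathcal B=\sigma\{\omega_y;|y|\le R\}$ to get
\begin{align*}
\|b(0)-\E[b(0)|\mathcal B]\|_p&\le C_p\Bigl\|\sup_{|y|>R}(1+|y|)^{-\alpha/2}b^\sharp(y)\Bigr\|_p\\
&\le C_p\|b\|_p\Bigl(\sum_{|y|>R}(1+|y|)^{-\alpha p/2}\Bigr)^{1/p}.
\end{align*}
For $p>4/\alpha$ and $R=R(p)$ large, this is at most $\frac12\|b\|_p$. Now let $\omega'$ be obtained by resampling all sites $|y|\le R$. By~\eqref{eq-diff}, $|b(0)|\le C_Rb'^\sharp(0)$, and $\omega'$ is independent of $\mathcal B$. So $|\E[b(0)|\mathcal B]|\le C_R\|b\|_2$. This proves the first estimate.

Similarly $\operatorname{osc}_yu_\lambda(0)\le C(\nabla_\lambda g_\lambda)^\sharp(y)b^\sharp(y)$. By Lemma~\ref{lem-Meyers} and~\eqref{eq-h}, $\sum_y(1+|y|)^\alpha|\nabla_\lambda g_\lambda(y)|^2\le C_\alpha\lambda^{-\alpha/2}$. Hence $\|u_\lambda-\E u_\lambda\|_p\le C_{p,\alpha}\lambda^{-\alpha/4}$, with $\alpha>0$ arbitrarily small. Since $\rho d=-\nabla^*Ae$ has mean zero, $\E[\rho u_\lambda]=0$, and the bound on $u_\lambda$ follows.

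The operator $P$ contracts stationary fields in $L^p(\rho\,d\PP)$, so $\|w_\lambda\|_p\le C\|u_\lambda\|_p$. Finally, $(\lambda\rho+L)w_\lambda=\lambda\rho u_\lambda$ gives $\|\nabla_\lambda w_\lambda\|_2\le C\lambda^{1/2-\eps}$. Interpolate with the bound $C\lambda^{-\eps}$ in $L^{2p}$.
\end{proof}

Let $Z_k$ be the chain started at $0$, with $\omega$ distributed as $\bar\rho^{-1}\rho(0)\,d\PP$. By~\eqref{eq-H1}, the environment seen from $Z_k$ is stationary and ergodic.

\begin{cor} \label{cor-corr}
As $\lambda\to0$, $\nabla u_\lambda$ converges in every $L^p$ to a gradient $\nabla\chi$. The field $E$ defined by $Ee=e+\nabla\chi$ satisfies $\nabla^*AE=0$. Moreover:
\begin{itemize}
\item[(a)] With $Y_n=\chi(Z_n)-\chi(0)$, the sequence $e\cdot Z_n+Y_n$ is a martingale, and $\|Y_n\|_p\le C_{p,\eps}n^\eps$.
\item[(b)] $\|\sum_{k\ge0}a_kP^kd\|_p\le C_{p,\eps}\sum_{k\ge1}k^\eps|a_k-a_{k-1}|$ for exponentially decaying $a_k$.
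\item[(c)] If $\omega'$ is obtained by resampling finitely many sites, then a.s.\ the columns of $E-E'$ lie in the range of $H_0$, and those of $AE-A'E'$ lie in its kernel.
\end{itemize}
\end{cor}

\begin{proof}
Integrating $\partial_\lambda\nabla u_\lambda=-\lambda^{-1}\nabla w_\lambda$ gives convergence at rate $\lambda^{c_p}$. Since $\lambda u_\lambda\to0$, the function $e\cdot z+\chi(z)$ is harmonic for $P$. By stationarity, $\|Y_n\|_p\le C\|u_\lambda\|_p+Cn\|\nabla\chi-\nabla u_\lambda\|_p$, and we take $\lambda$ of order $n^{-1/c_p}$. The sum $\sum_{k<n}P^kd(0)$ is minus the expectation of $Y_n$ given $\omega$, so (b) follows by summation by parts. By~\eqref{eq-diff} and Fatou's lemma, $E-E'\in\ell^2$. A field in $\ell^2$ lies in the range of $H_0$ if it is curl free, and in the kernel if it is divergence free. This gives (c).
\end{proof}

\subsection{Two-scale expansion}

Let $v_\lambda=-\lambda\partial_\lambda g_\lambda$, so that $\nabla_\lambda v_\lambda=R_\lambda^*(\sqrt\lambda\rho g_\lambda,0)$. Let $V$ be the function on $\R^2$ with Fourier transform $\bar\rho(\bar\rho+k\cdot Kk)^{-2}$.

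\begin{prop} \label{prop-two}
Put $N=\lambda^{-1/2}$. For some $q>2$, the fields $\nabla_\lambda v_\lambda$ are bounded in $\ell^2L^q$, and $\nabla v_\lambda-\tilde E(\nabla V)_N\to0$ in $\ell^2L^q$.
\end{prop}

\begin{proof}
Let $\zeta$ be a bounded stationary scalar field, let $F\in L^2(\R^2)$, and solve $(\bar\rho-\nabla\cdot K^T\nabla)U=(\E\zeta)F$. We claim that
\begin{align} \label{eq-two}
R_\lambda^*(\zeta F_N,0)-B\to0\ \text{ in }\ell^2L^2,\qquad B=(U_N,\tilde E(\nabla U)_N).
\end{align}
By Lemma~\ref{lem-osc}, $(I-H_\lambda)B\to0$. By the same lemma,
\[
H_\lambda\bigl(A^*B-(\zeta F_N,0)\bigr)=H_\lambda\bigl(\bar\rho U_N-(\E\zeta)F_N,\,K^T(\nabla U)_N\bigr)+o(1),
\]
and this tends to zero by the equation for $U$. Since $R_\lambda^*=R^*_\lambda H_\lambda$ and $R_\lambda^*A^*H_\lambda=H_\lambda$, the claim follows.

Fix $r<2<q$ as in Lemma~\ref{lem-Meyers}. The Gagliardo--Nirenberg inequality, applied to $z\mapsto\|f(z)\|_{L^q}$, gives
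\[
\|\sqrt\lambda f\|_{\ell^2L^q}\le CN^{1-2/r}\|\nabla_\lambda f\|_{\ell^rL^q}.
\]
By~\eqref{eq-h}, $\|h_\lambda\|_{\ell^r}\le CN^{2/r-1}$. Hence $\sqrt\lambda g_\lambda$, and therefore $\nabla_\lambda v_\lambda$, is bounded in $\ell^2L^q$.

Now replace $\delta_0$ in the definition of $g_\lambda$ by $\sqrt\lambda F_N$, where $F$ is a smooth probability density supported in $\{|x|\le\eps\}$. This replaces $h_\lambda$ by an average of its translates by at most $2\eps N$, which changes it by $O((\eps N)^{2/r-1})$ in $\ell^r$. So $\sqrt\lambda g_\lambda$ changes by $O(\eps^{2/r-1})$ in $\ell^2L^q$. Apply~\eqref{eq-two} with $\zeta=1$ and let $\eps\to0$. We obtain $\sqrt\lambda g_\lambda-G_N\to0$ in $\ell^2L^2$, where $G$ is the Green function of $\bar\rho-\nabla\cdot K\nabla$. A second application, with $\zeta=\rho$ and $F=G$, gives the required convergence in $\ell^2L^2$. Interpolate, decreasing $q$.
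\end{proof}

\subsection{Proof of Theorem~\ref{thm-walk}}

\paragraph{The variance of $w_\lambda$}
Take $\omega'=\omega^y$ and apply $-\lambda\partial_\lambda$ to the second identity in~\eqref{eq-diff}. With $\delta A=A-A'$ and $\delta\rho=\rho-\rho'$,
\begin{align*}
w_\lambda(0)-w'_\lambda(0)={}&-(\nabla v_\lambda,\delta A(e+\nabla u'_\lambda))-(\nabla g_\lambda,\delta A\nabla w_\lambda')\\
&+\lambda(g_\lambda-v_\lambda,\delta\rho\,u_\lambda')-\lambda(g_\lambda,\delta\rho\,w'_\lambda).
\end{align*}
The last three terms are bounded by
\[
C\bigl(|\nabla_\lambda g_\lambda|+|\nabla_\lambda v_\lambda|\bigr)^\sharp(y)\,\bigl(|\nabla_\lambda w'_\lambda|+\sqrt\lambda|u'_\lambda|\bigr)^\sharp(y).
\]
As a function of $y$, the first factor is $O(|\log\lambda|^{1/2})$ in $\ell^2L^q$, by Lemma~\ref{lem-Meyers}, \eqref{eq-h} and Proposition~\ref{prop-two}. The second is $O(\lambda^{c_p})$ in every $L^p$. In the first term we use Corollary~\ref{cor-corr} and Proposition~\ref{prop-two}. Decreasing $q>2$ again, we obtain
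\begin{align} \label{eq-sens}
w_\lambda(0)-w'_\lambda(0)=-(\nabla V)_N(y)\cdot\Theta(\omega,\omega^y)e+o(1)\quad\text{in }\ell^2L^q .
\end{align}

The conditional expectations of the left-hand side given $\cF_y$ are martingale differences with sum $w_\lambda(0)-\E w_\lambda$. By Burkholder's inequality, this sum is bounded in $L^q$. Also $\E[\rho w_\lambda]=0$. Since $\nabla w_\lambda\to0$, we can replace $\rho$ here by its average over any fixed box, with error $o(1)$. Taking the box large shows that $\E w_\lambda\to0$.

Replacing $\lambda$ by $a\lambda$ replaces $V(x)$ by $V(\sqrt a\,x)$. The Fourier transform of the latter is $\bar\rho^{-1}\hat\psi_a(k\cdot Kk/\bar\rho)$, where $\psi_a(t)=ate^{-at}$ and $\hat\psi$ denotes the Laplace transform. So~\eqref{eq-sens} and Plancherel's theorem give
$\E[w_{a\lambda}w_{a'\lambda}]\to\mathcal Q(\psi_a,\psi_{a'})$, where
\[
\mathcal Q(\psi,\tilde\psi)=\frac1{(2\pi\bar\rho)^2}\int_{\R^2}\E[(k\cdot\xi e)^2]\;\widehat{\psi*\tilde\psi}\,(k\cdot Kk/\bar\rho)\,dk .
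\]
Evaluating the Gaussian integral in $k$ shows that $\mathcal Q(\psi,\tilde\psi)=e\cdot\Gamma e\int_0^\infty(\psi*\tilde\psi)(t)t^{-2}dt$.

\paragraph{Parts (a) and (b)}
By Corollary~\ref{cor-corr}(b), $W^\psi_\lambda=O(\lambda^{-\eps})$ and $(I-P)W_\lambda^\psi=O(\lambda^{1-\eps})$ in every $L^p$. The gradient bound follows from~\eqref{eq-H3} and interpolation. Since $w_\lambda=\lambda\sum_k(k+1)(1+\lambda)^{-k-2}P^kd$, the same corollary gives $W_\lambda^{\psi_a}-w_{a\lambda}\to0$ in every $L^p$.

Next, $d=\lambda^{-1}(1+\lambda-P)^2w_\lambda$. With $a_k=\psi(\lambda k)$, this yields
\[
W_\lambda^\psi=\lambda^{-1}\sum_{k\ge0}\bigl((1+\lambda)^2a_k-2(1+\lambda)a_{k-1}+a_{k-2}\bigr)P^kw_\lambda .
\]
Hence $\limsup\|W_\lambda^\psi\|_q\le C\|\psi\|_*$, where $\|\psi\|_*=|\psi'(0)|+\int_0^\infty|(1+\partial)^2\psi|$. This proves (a).

The form $\mathcal Q$ is continuous for this norm, because $|\hat\psi(x)|\le\|\psi\|_*(1+x)^{-2}$. It remains to see that the $\psi_a$ span a dense subspace. Suppose that $\gamma\psi'(0)+\int h\,(1+\partial)^2\psi$ vanishes on every $\psi_a$, where $\gamma\in\R$ and $h\in L^\infty$. Then $\partial_a\{(1-a)^2\hat h(a)\}=\gamma$, so $\hat h(a)=\gamma/(a-1)$. As $\hat h$ is finite at $a=1$, we get $\gamma=0$ and $h=0$. This proves (b).

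\paragraph{Part (c)}
We first show that $\Theta$ is a cocycle. The expression $\Theta(\omega,\omega')+\Theta(\omega',\omega'')-\Theta(\omega,\omega'')$ equals
\[
((A-A')^*\tilde E,E'-E'')+(\tilde E'-\tilde E,(A'-A'')E'').
\]
By Corollary~\ref{cor-corr}(c) for $A^*$ and for $A$, the two terms equal $+(\tilde E'-\tilde E,A'(E'-E''))$ and $-(\tilde E'-\tilde E,A'(E'-E''))$ respectively.

For a finite set $S\subset\Z^2$, let $U_S=\E[\Theta(\omega,\omega^S)|\omega]$, where $\omega^S$ is resampled on $S$. The cocycle identity gives $\Theta(\omega,\omega')=U_S(\omega)-U_S(\omega')$ when $\omega'$ is resampled on a subset of $S$. So for $y\in S$, $U_{\{y\}}$ is $U_S$ minus its average over $\omega_y$. Therefore, in the Hoeffding decomposition of $U_{\{y\}}$, the component indexed by $S$ vanishes if $y\notin S$ and is the same for all $y\in S$. The translate of $\xi$ to $y$ is the sum of the components with $\max S=y$. If $\Gamma=0$, then $\xi=0$ and all components vanish. Thus $\Theta(\omega,\omega^y)=0$ for all $y$, and so $\Theta(\omega,\omega^S)=0$ a.s.\ for every finite $S$.

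Let $\omega^\circ$ be independent of $\omega$ with law $\nu'^{\Z^2}$, and write $K^\circ=K(\nu')$. Let $\mathbb D$ be the unit disk, and let $\omega'$ equal $\omega^\circ$ on $N\mathbb D$ and $\omega$ elsewhere. By absolute continuity, $\Theta(\omega,\omega')=0$ a.s. We compute its asymptotics as $N\to\infty$.

Let $U$, with $\nabla U\in L^2(\R^2)$, solve $\nabla\cdot(K^\circ1_{\mathbb D}+K1_{\mathbb D^c})(e+\nabla U)=0$. By Newton's theorem on the potential of an ellipse, for a constant vector $p$ the solution of $\nabla\cdot(K\nabla U_p+1_{\mathbb D}p)=0$ has a constant gradient $-Jp$ in $\mathbb D$. The matrix $I+J(K^\circ-K)$ is injective, by uniqueness for the problem with $e=0$. Hence $e+\nabla U$ equals $e^\circ=(I+J(K^\circ-K))^{-1}e$ in $\mathbb D$. Put
\[
F=1_{\mathbb D^c}\nabla U-1_{\mathbb D}e,\qquad B=E^\circ(1_{\mathbb D}e^\circ)_N+EF_N .
\]
By~\eqref{eq-H4}, $A'$ is exponentially close to $A^\circ$ inside $N\mathbb D$ and to $A$ outside, in terms of the distance to the boundary. Therefore
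\[
A'B+N^{-1}(A'-A)Ee=(A^\circ E^\circ)(1_{\mathbb D}e^\circ)_N+(AE)F_N+o(1)\quad\text{in }\ell^2L^2.
\]
By Lemma~\ref{lem-osc} and the equation for $U$, the image of this field under $H_0$ tends to zero, and $(I-H_0)B\to0$. By Corollary~\ref{cor-corr}(c), the field $N^{-1}(E'-E)e$ satisfies the same two relations exactly. As in~\eqref{eq-two}, $N^{-1}(E'-E)e-B\to0$ in $\ell^2L^2$. The ergodic theorem now gives
\[
N^{-2}\Theta(\omega,\omega')e\to\pi\,\E[\tilde E^T(A-A^\circ)E^\circ]\,e^\circ=\pi(K-K^\circ)e^\circ
\]
in probability, where the equality uses the independence of $\omega$ and $\omega^\circ$. The vectors $e^\circ$ span $\R^2$, so $K^\circ=K$. \qed

\section{A renewal structure for nonperiodic Lorentz gases}
\label{sec-renewal}

In this section the table is arbitrary and all constants depend only on $\kappa$.

\subsection{Statement of the renewal theorem}

The collision space is $M=\bigsqcup_\alpha M_\alpha$, with one cylinder for each scatterer $\alpha$. Its coordinates are the arclength $r$, measured from the rightmost point of the scatterer, and the angle $\varphi\in[-\frac\pi2,\frac\pi2]$ with the normal. The collision map $T$ preserves the infinite measure $d\mu=\cos\varphi\,dr\,d\varphi$. The involution $\iota(r,\varphi)=(r,-\varphi)$ conjugates $T$ to $T^{-1}$. The {\em itinerary} of a point is the sequence of scatterers that it visits.

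For $z\in\Z^2$, let $\beta(z)$ be a scatterer nearest to $z$. An {\em excursion} from $z$ to $z'$ is a string $w=(z;\alpha_0,\dots,\alpha_n;z')$ with $\alpha_0=\beta(z)$, $\alpha_n=\beta(z')$ and $|w|=n\ge1$, in which consecutive scatterers are visible from each other.

\begin{thm} \label{thm-renewal}
For every table there are weights $\rho(z)$, and probabilities $p(w)$ on the excursions from each $z$, commuting with translations by $\Z^2$, with the following properties.
\begin{itemize}
\item[(a)] $\sum_{w\text{ from }z}p(w)e^{c|w|}\le C$, and~\eqref{eq-H1} holds for $P(z,z')=\sum_{w\text{ from }z\text{ to }z'}p(w)$.
\item[(b)] Let $w_1,w_2,\dots$ be the Markov chain of excursions started at $z$, and let $\alpha_0,\alpha_1,\dots$ be their concatenation. For every finite string $\sigma$ of scatterers,
\[
\mu(\text{the itinerary begins with }\sigma)=\sum_z\rho(z)\,\bE_z\#\{0\le j<|w_1|:\alpha_j\alpha_{j+1}\cdots\text{ begins with }\sigma\}.
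\]
\item[(c)] If two tables agree within distance $R$ of $z$, then
\[
|\rho(z)-\rho'(z)|+\sum_{w\text{ from }z}|p(w)-p'(w)|e^{c|w|}\le Ce^{-cR}.
\]
\end{itemize}
\end{thm}

All choices below are made by fixed measurable rules that commute with translations and use only the finitely many scatterers involved. The resulting functions of the table are universally measurable.

\subsection{Standard estimates}

We use the usual open homogeneity strips, bounded by the lines $|\varphi|=\frac\pi2-k^{-2}$, $k\ge k_*$. The {\em symbol} of a point is its scatterer together with its strip. A {\em domain} is the open set of points $x$ for which $x$ and $Tx$ have two given symbols.

A {\em u-curve} is an open arc in one strip which is the graph of a function $\varphi(r)$ with $\kappa\le\varphi'\le2\kappa^{-1}$, with $\varphi'$ Lipschitz and $|\varphi''|\le B_1+B_2\cos^2\varphi$. Differentiating the formula for the slope $\varphi_1'$ of the image gives
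$|\varphi_1''|\le C+\cos^2\varphi_1\cos\varphi\,(c+\cos\varphi)^{-3}|\varphi''|$.
So for suitable $B_1,B_2$ this class is invariant, and it is the same for all tables.

We say that $T^n$ is {\em regular} on a subarc $V$ of a u-curve if each of $V,TV,\dots,T^{n-1}V$ lies in one domain. Then $T^nV$ is a u-curve, called a {\em regular image}. The maximal such arcs are the {\em $n$-components}. Write $J_n$ for the expansion of $T^n$ along the curve, and $r_n(x)$ for the distance from $T^nx$ to the ends of the image of its $n$-component. The homogeneous stable and unstable manifolds are denoted $W^s(x)$ and $W^u(x)$.

The following facts are proved in~\cite[Chapters~4 and~5]{CM}. The proofs use only the bounds in Definition~\ref{def-gas}; see~\cite{SYZ} for uniformity of the constants and~\cite{Lenci03} for infinite tables.

\begin{itemize}
\item[(B1)] There is $\Lambda>1$ such that on each $n$-component, $J_n\ge c\Lambda^n$ and $|\log J_n(x)-\log J_n(y)|\le C|T^nx-T^ny|^{1/3}$. If $T$ is regular on $V$, then $|TV|\le C|V|^{1/2}$.
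\item[(B2)] (One-step expansion and growth lemma.) There is $\delta_0>0$ such that $\sum_V(\inf_VJ_1^*)^{-1}\le\theta$, where $V$ runs over the $1$-components of any u-curve of length at most $\delta_0$ and $J^*$ is the expansion in an equivalent metric. On every u-curve, $\Leb(r_n<\eps)\le C\eps$ for all $n$.
\item[(B3)] Let $b(x)$ be the minimum of $\delta_0$ and the distance, in the maximum norm, from $x$ to the complement of its domain. If $b(T^nx)\ge\eps\Lambda^{-n}$ for all $n\ge0$, then $W^s(x)$ extends a distance $c\eps$ on both sides of $x$. The stable and unstable laminations are absolutely continuous. The stable holonomy $x\mapsto y$ between two u-curves has Jacobian $e^{O(\theta^n)}J_n(x)/J_n(y)$, for every $n\ge0$.
\end{itemize}

The image of a u-curve has boundedly many components in the $k$th strip, and there $J_1\ge ck^2$. By the chain rule, the $n$-components therefore satisfy
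\begin{align} \label{eq-count}
\textstyle\sum_V|V|^{2/3}\le C^n\qquad(n\ge1).
\end{align}

Order nearby points of $M$ coordinatewise. Decreasing $\delta_0$, we have the following.

\begin{lemma} \label{lem-convex}
(a) If $x\le y\le x'$, $|x-x'|\le4\delta_0$, and $x,x'$ lie in one domain, then so does $y$. Hence, if two points of a u-curve have the same symbols and stay within $\delta_0$ of each other up to time $n$, then $T^n$ is regular on the arc between them.

(b) On a u-curve of length at most $\delta_0$ inside a domain, each set $\{b\ge t\}$ is an arc.

(c) On any u-curve, $\Leb(t\le b\circ T^n\le t+\eps)\le C\eps^{1/2}$ whenever $0\le t<t+\eps<\delta_0$.
\end{lemma}

\begin{proof}
(a) An increasing path from $x$ through $y$ to $x'$ is a divergent family of rays. The two outer rays hit the same scatterer. Together with the chord joining their endpoints, they bound a region of width $O(\delta_0)$. No other scatterer can enter this region or fit inside it, so the inner rays hit the same scatterer transversally. The image path is monotone, so it stays in one strip.

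(b) Apply (a) to translates of the three points.

(c) If $b(x),b(x')\ge t$ and both $y-x$ and $x'-y$ exceed $(\eps,\eps)$, then (a) gives $b(y)>t+\eps$. So for each $(n+1)$-component $V$, the set $\{t\le b\le t+\eps\}$ has length at most $C\min\{\eps,|T^nV|\}$ in $T^nV$. By distortion, we may replace it by the $\eps$-neighbourhood of the ends of $T^nV$. There $r_{n+1}\le C\eps^{1/2}$ by (B1), and (B2) applies.
\end{proof}

\subsection{Magnets and pieces}

Let $l_0$ be a small constant, fixed in Appendix~\ref{sec-access}. For $a\in\{0,1,\dots,\infty\}$, define
\[
\Omega^a=\{x\in M: b(T^kx)\ge\delta\Lambda^{-(k+a)/2}\text{ for all }k\ge0\},
\]
so that $\Omega^\infty$ imposes no condition. We call $a$ the {\em age}. For a u-curve $\gamma$ of length $l_0$, let $\gamma^\circ$ be its middle third and let $\Omega(\gamma)=\gamma^\circ\cap\Omega^0$. By Lemma~\ref{lem-convex}(c), we can fix $\delta<\delta_0/4$ so that $\Leb\Omega(\gamma)\ge l_0/6$ for all $\gamma$ and all tables.

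Two curves are {\em $\eta$-close} if their Hausdorff distance is less than $\eta$. By (B3), we can fix $\eta\ll\delta$ so that the following hold when a u-curve $U$ is $\eta$-close to $\gamma$.
\begin{itemize}
\item The stable manifold of each $x\in\Omega(\gamma)$ meets $U$ at a point $y$ with $|T^kx-T^ky|\le C\eta\Lambda^{-k}\le\frac12\delta\Lambda^{-k}$ for all $k\ge0$.
\item If $y\in U$ is near $\gamma^\circ$ and $b(T^ky)\ge\frac14\delta\Lambda^{-k/2}$ for all $k\ge0$, then $W^s(y)$ meets $\gamma$ at a point $x$, with the same bound on $|T^kx-T^ky|$.
\end{itemize}

\begin{lemma} \label{lem-start}
There is $l_1\in(0,\min\{\delta_0,l_0/4\})$ with the following property. For every $n$, every such $\gamma$ has a subarc $V\subset\gamma^\circ$ with $|V|\ge c_n$ on which $T^n$ is regular, such that $|T^nV|\ge l_1$ and $b\circ T^k\ge\delta\Lambda^{-k/2}$ on $V$ for $k<n$.
\end{lemma}

\begin{proof}
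By (B2) and~\eqref{eq-count}, some $n$-component of $\gamma^\circ$ has length at least $c_n$, has image of length at least $c$, and contains $\Omega(\gamma)$ in proportion at least $\frac1{12}$. Cut its image into boundedly many arcs, so short that all their preimages have length at most $\delta_0$. By distortion, one of them contains two points of $T^n\Omega(\gamma)$ at distance at least some $l_1$ independent of $n$. Apply Lemma~\ref{lem-convex}(b) to the arc between them.
\end{proof}

Fix $D_0$ such that every scatterer is within $D_0$ of some $\beta(z)$, and $\beta(z')$ is within $D_0$ of $\beta(z)$ when $|z-z'|=1$. The next result is proved in Appendix~\ref{sec-access}.

\begin{prop} \label{prop-magnet}
One can choose u-curves $\gamma_z\subset M_{\beta(z)}$ of length $l_0$, depending only on the table within a bounded distance of $z$, such that the following holds. Every u-curve of length at least $l_1$, on a scatterer within $D_0$ of $\beta(z)$, has a subarc $V$ with $|V|\ge c$ and a regular image $T^nV$, $n\le C$, that is $\eta$-close to $\gamma_z$.
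\end{prop}

Write $\Omega_z=\Omega(\gamma_z)$. Suppose that a regular image $T^nV$ is $\eta$-close to $\gamma_z$. Slide $\Leb|_{\Omega_z}$ along stable manifolds to $T^nV$, and pull it back to $V$. We call the resulting measure a {\em piece} with base $V$, depth $n$ and target $z$. Its itinerary consists of a fixed string of $n$ scatterers, followed by an itinerary distributed as under $\Leb|_{\Omega_z}$.

For the pieces given by Proposition~\ref{prop-magnet}, the support stays a distance $c$ from the ends of $T^kV$ for $k\le n$. Hence $b\circ T^k\ge c$ on the support for $k<n$, by Lemma~\ref{lem-convex}(a). For $k\ge n$ we have $b\circ T^k\ge\frac12\delta\Lambda^{-(k-n)/2}$. So these pieces are supported in $\Omega^{a_0}$ for some constant $a_0$.

\begin{lemma} \label{lem-neigh}
If $|z-z'|=1$, there is a piece supported in $\Omega_z$ with target $z'$, depth between $1$ and $C$, and base of length at least $c$.
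\end{lemma}

\begin{proof}
Start with the curve $T^nV$ of Lemma~\ref{lem-start}. Choose a nearest neighbour path $z_1,\dots,z_m=z'$ with $m\le Cn$, where $\beta(z_1)$ is within $D_0$ of this curve. Use Proposition~\ref{prop-magnet} to reach a curve close to $\gamma_{z_1}$. Apply it again to the middle third of that curve to reach $\gamma_{z_2}$, and so on. On the support of the final piece, $b\circ T^k\ge c$ from time $n$ until arrival at $z'$, with $c$ independent of $n$. So for a large fixed $n$ the support lies in $\Omega^0$. The conditions to be checked involve boundedly many collisions, so the choice can be made locally.
\end{proof}

\subsection{Decomposition into pieces}

Pieces are carried by Cantor sets that depend on the whole table. The next lemma shows that what remains after subtracting a piece is nevertheless a mixture of arcs with local weights.

\begin{lemma} \label{lem-subtract}
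Let $U$ be a u-curve with $|U|\ge l_1$, carrying a probability density $\phi$ with $|\log\phi(x)-\log\phi(y)|\le C|x-y|^{1/3}$. Let $f$ be a sum of at most four densities of pieces in $U$, each with depth at most $C$ and base of length at least $c$. There are constants $c_0>0$ and $k_0$ such that
\[
\phi-c_0f=\sum_{k\ge k_0}\phi_k,\qquad \int\phi_k\le C\theta^k .
\]
Here $\phi_k\ge0$ is constant on the dyadic subarcs of $U$ of generation $k$, and these have length at most $\delta_0$. Given $\phi$ and the bases, depths and targets, $\phi_k$ depends only on the table within distance $k$ of $U$.
\end{lemma}

\begin{proof}
Let $f_k(y)$ be the supremum of $f'(y')$ over all $y'$ in the dyadic arc of generation $k$ containing $y$, and over all tables agreeing with ours within distance $k$ of $U$. For $k\ge k_0$ these functions decrease in $k$, and $f\le f_k\le C$. We claim that
\begin{align} \label{eq-major}
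\textstyle\int(f_k-f)\le C\theta^k .
\end{align}
Granting this, subtract $c_0f_k$ from the infimum of $\phi$ on each dyadic arc of generation $k$. For small $c_0$, this gives an increasing sequence of nonnegative step functions converging geometrically to $\phi-c_0f$ in $L^1$. Its first term and its increments are the $\phi_k$.

By (B1), it suffices to prove~\eqref{eq-major} for one piece of depth zero on a curve $\eta$-close to $\gamma=\gamma_z$, with the supremum taken over $|y'-y|\le C2^{-k}$. Let $j=[c_1k]$, with $c_1$ so small that the tables under consideration have the same dynamics on both curves, and the same function $b$, up to time $3j$. Discard the points $y$ that
\begin{itemize}
\item[(i)] are within $C2^{-k}$ of an end of their $3j$-component, or
\item[(ii)] satisfy $b(T^ny)<2\delta\Lambda^{-n/2}$ for some $n>j$.
\end{itemize}
By~\eqref{eq-count} and Lemma~\ref{lem-convex}(c), these sets have measure at most $C^{3j}2^{-k/3}$ and $C\Lambda^{-j/4}$. Both are $O(\theta^k)$ if $c_1$ is small.

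Let $y$ be a remaining point. Suppose that $f'(y')>0$ for some admissible table and $y'$, and let $x'\in\Omega'(\gamma)$ be the corresponding point. Since $y,y'$ lie in one $3j$-component, $b(T^ny)\ge\frac14\delta\Lambda^{-n/2}$ for $n\le j$. The same holds for $n>j$ by (ii). So $W^s(y)$ meets $\gamma$ at a point $x$.

Up to time $2j$, the points $x,x'$ have the same symbols and stay within $\delta_0$. By Lemma~\ref{lem-convex}(a) and (B1), $|T^nx-T^nx'|\le C\Lambda^{-j}$ for $n\le j$. Hence $x$ is within $C\Lambda^{-j}$ of $\gamma^\circ$, and it satisfies the conditions defining $\Omega^0$ up to an error $C\Lambda^{-j}$ for $n\le j$. By (ii) it satisfies them exactly for $n>j$. By Lemma~\ref{lem-convex}(c) and (B3), $x\in\Omega(\gamma)$ unless $y$ lies in a further set of measure $Cj\Lambda^{-j/2}$. Finally, if $x\in\Omega(\gamma)$, then (B3) with $n=j$ and (B1) give $f'(y')=f(y)(1+O(\theta^j))$. This proves~\eqref{eq-major}.
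\end{proof}

\begin{prop} \label{prop-decomp}
Let $I$ be a u-curve with $|I|\le\delta_0$, and let $a$ be any age. Then
\[
\Leb|_{I\cap\Omega^a}=\sum_ic_im_i ,
\]
where $c_i>0$ and the $m_i$ are pieces of positive depth. Each term has a {\em range} $R_i$, at least its depth, such that $\sum_ic_ie^{\sigma R_i}\le C|I|^{1-C\sigma}$ for small $\sigma>0$. The coefficients, bases, depths and targets of the terms with $R_i\le R$ depend only on the table within distance $CR$ of $I$.
\end{prop}

\begin{proof}
We proceed in rounds. Split $I$ into $1$-components, delete the points with $b<\delta\Lambda^{-a/2}$, apply $T$, and increase the age by one. By Lemma~\ref{lem-convex}(b), at most one arc survives in each component. Repeat this on each image until it is longer than $\delta_0$. By (B2), the arcs of $I$ that survive and remain short for $n$ steps satisfy $\sum(\inf J_n^*)^{-1}\le\theta^n$. Their total length is therefore at most $C\theta^n$.

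On each long image $U$, the transported measure is a multiple of a density $\phi$ as in Lemma~\ref{lem-subtract}. If the age is at least $a_0$, let $f$ be the density of a piece from Proposition~\ref{prop-magnet}. Otherwise let $f=0$. The piece satisfies all remaining conditions, so its pullback to $I$, with its coefficient, becomes a term of the decomposition. By Lemma~\ref{lem-subtract}, the remainder is a positive combination of Lebesgue measures on dyadic arcs. Each of these starts a new round with the current age. The range of a term is its depth plus the sum of the generations used on the way to it. This gives the locality statement.

Normalise $\Leb|_I$ and view the procedure as a random process with killing. The duration $n$ of the first round has $\bE e^{\sigma n}\le C|I|^{-C\sigma}$. A dyadic arc has generation $k$ with probability at most $C\theta^k$, and the next round then lasts more than $n$ steps with probability at most $C2^k\theta^n$. So the range gained from one long curve to the next has uniformly exponential tails. In each round after the first $a_0$, the process stops with probability at least $c$. For small $\sigma$, the contribution of the $m$th round to $\sum c_ie^{\sigma R_i}$ is therefore at most $C(1-c/2)^m|I|^{1-C\sigma}$. The mass that is neither deleted nor assigned to a piece tends to zero.
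\end{proof}

\subsection{Proof of Theorem~\ref{thm-renewal}}

\paragraph{The excursions}
Apply Lemma~\ref{lem-subtract} to the uniform density on $\gamma_z^\circ$ and the four pieces of Lemma~\ref{lem-neigh}. Then apply Proposition~\ref{prop-decomp} with $a=0$ to each dyadic arc, adding its generation to the range. This gives $\Leb|_{\Omega_z}=\sum c_im_i$ with $\sum c_ie^{cR_i}\le C$.

Each piece determines an excursion. For $w$ from $z$ to $z'$, let $p(w)$ be the sum of $c_i\Leb\Omega_{z'}/\Leb\Omega_z$ over the corresponding pieces. The bounds on $p$ and $P$ in (a) follow. If two tables agree within distance $R$ of $z$, then the two values of $\Leb\Omega_z$ differ by $O(e^{-cR})$, by Lemma~\ref{lem-convex}(c). Together with the locality of the $c_i$, this gives the estimate on $p-p'$ in (c).

Let $Q_z$ be the law of the itinerary under normalised $\Leb|_{\Omega_z}$. We have shown that $Q_z$ is the law of an excursion chosen according to $p$, followed by an itinerary with law $Q_{z'}$. By iteration, $Q_z$ is the law of the concatenation in (b).

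\paragraph{The weights}
Foliate $M_\alpha$ by segments of slope $\kappa$ and write $\cos\varphi=\int_0^11_{\{\cos\varphi>t\}}dt$. Cut the segments into short arcs within strips, and apply Proposition~\ref{prop-decomp} with $a=\infty$. The $k$th strip has width $O(k^{-3})$, so the bounds are summable. Thus under $\mu|_{M_\alpha}$ the itinerary consists of an initial string, whose length has exponential tails, followed by the chain of excursions.

Sum over $\alpha$, and let $\rho_n(z)$ be the mass of the event that an excursion from $z$ starts at time $n$. On this event the $n$th scatterer is $\beta(z)$, so $\rho_n(z)\le\mu(M_{\beta(z)})\le C$ by invariance. The mass that is at a given scatterer at time $n$, and has not completed its initial string earlier, is $O(n^2\theta^n)$. Consequently
\[
\rho_n(z')=\sum_z\ \sum_{w\text{ from }z\text{ to }z'}\rho_{n-|w|}(z)p(w)+O(n^2\theta^n),
\]
and the left-hand side of (b) equals
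\[
\sum_z\sum_{j\le n}\rho_{n-j}(z)\,\bP_z(|w_1|>j,\ \alpha_j\alpha_{j+1}\cdots\text{ begins with }\sigma)+O(n^2\theta^n).
\]
Any pointwise limit point $\rho$ of the Ces\`aro averages of $\rho_n$ therefore satisfies $\rho\le C$, $\rho P=\rho$ and (b).

Let $n(z,y)\le Ce^{-c|z-y|}$ be the expected number of $j<|w_1|$ with $\alpha_j=\beta(y)$, starting from $z$. By (b),
\begin{align} \label{eq-occ}
\textstyle\sum_z\rho(z)n(z,y)=\mu(M_{\beta(y)})\ge c.
\end{align}
So $\rho\ge c$ somewhere within a bounded distance of $y$. Since $\rho P=\rho$ and $P\ge c$ between neighbours, $\rho(y)\ge c$. This completes (a).

\paragraph{Locality of the weights}
Let two tables agree within distance $R$ of $0$, let $\rho,\rho'$ be any limit points as above, and put $h=(\rho-\rho')/\rho$. By~\eqref{eq-occ},
\[
Sf(y)=\mu(M_{\beta(y)})^{-1}\sum_z\rho(z)n(z,y)f(z)
\]
is an averaging operator with exponentially decaying kernel. Hence $\|f\|\le\|Sf\|+C\|\nabla f\|$ in $\ell^2$. Also $c\|\nabla f\|^2\le(f,L^*f)$, where $L=\rho(I-P)$. Together these give
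\[
\|f\|\le C(\|Sf\|+\|L^*f\|).
\]
Both $L^*h=\rho'(P-P')$ and $Sh$ are bounded, and both are $O(e^{-cR})$ for $|z|\le R/2$. Apply the last inequality to $f=e^{-\eps|z|}h$. Conjugating $S$ or $L^*$ by $e^{-\eps|z|}$ changes it by $O(\eps)$ in norm. For a small fixed $\eps$ this error is absorbed, and we get $|h(0)|\le\|f\|\le Ce^{-cR}$. This proves (c). Taking the two tables equal shows that $\rho$ is unique, so it is measurable and commutes with translations. \qed

\begin{cor} \label{cor-hyp}
For a random Lorentz gas, $P$ and $\rho$ satisfy~\eqref{eq-H1}--\eqref{eq-H4}.
\end{cor}

\begin{proof}
Let $[\alpha]\in\Z^2$ be the integer part of the centroid of $\alpha$. To an excursion $w$ associate the weight $\varpi(w)=\rho(z)p(w)$ and the lattice path $(y_j)=(z,[\alpha_0],\dots,[\alpha_n],z')$.

The total weight of the steps from $y$ to $y'$ is symmetric in $y,y'$. For the first and last steps this follows from $\rho P=\rho$. For the others it follows from Theorem~\ref{thm-renewal}(b), since $\mu(M_\alpha\cap T^{-1}M_{\alpha'})$ is symmetric by time reversal. So for finitely supported $g$, the weighted sum of $(g(y_j)+g(y_{j+1}))(f(y_j)-f(y_{j+1}))$ over all steps vanishes. Therefore
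\begin{align*}
(g,Lf)&=\sum_w\varpi(w)g(z)(f(z)-f(z'))\\
&=\sum_w\varpi(w)\sum_j\Bigl(g(z)-\frac{g(y_j)+g(y_{j+1})}2\Bigr)\bigl(f(y_j)-f(y_{j+1})\bigr).
\end{align*}
Write each difference as a sum of gradients along the lattice path that runs first horizontally and then vertically. This defines $A$, and~\eqref{eq-H2} and~\eqref{eq-H4} follow from Theorem~\ref{thm-renewal}(a),(c). For $g=f$, the inner sum telescopes to $\frac12(f(z)-f(z'))^2$. By stationarity this gives~\eqref{eq-H3}.
\end{proof}

\section{Application to the Lorentz flow}
\label{sec-flow}

\subsection{The flow as a suspension}

\begin{lemma} \label{lem-code}
If two trajectories without tangencies hit the same scatterers at collisions $-n,\dots,n$, then their positions and velocities at collision $0$ differ by $O(\theta^n)$.
\end{lemma}

\begin{proof}
Let $x_j$ be the difference of the $j$th collision points, and $y_j$ the difference of the outgoing velocities. Put $Q_j^-=x_j\cdot y_{j-1}$ and $Q_j^+=x_j\cdot y_j$. Free flight gives $Q_{j+1}^--Q_j^+\ge c|y_j|^2$. The law of reflection and strict convexity give $Q_j^+-Q_j^-\ge c\cos\varphi_j|x_j|^2$.

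By Definition~\ref{def-gas}(c), the collisions with $\cos\varphi_j\ge c$ occur with bounded gaps. At such a collision, $|Q_j^+|\le C(Q_{j+1}^--Q_j^-)$. So the bounded monotone sequence $Q_j^\pm$ grows geometrically forwards where it is positive, and backwards where it is negative. It is therefore $O(\theta^n)$ for $|j|\le n/2$. This bounds the $y_j$, and the $x_j$ with $\cos\varphi_j\ge c$. For the remaining collisions, note that two rays at distance $\eps$ enter a given scatterer at points $O(\eps^{1/2})$ apart.
\end{proof}

Let $\bP$ be the law under which $\omega$ has distribution $\bar\rho^{-1}\rho(0)\,d\PP$ and $(w_k)_{k\in\Z}$ is the two-sided stationary chain of excursions. Here $w_k$ goes from $Z_{k-1}$ to $Z_k$, and $Z_0=0$. The shift $\sigma$, which also translates $Z_1$ to the origin, preserves $\bP$ and is ergodic. Let $\cG_k$ be generated by $\omega$ and the $w_j$ with $j\le k$. In this section, $L^p$ refers to $\bP$.

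By Theorem~\ref{thm-renewal}(b) and Lemma~\ref{lem-code}, the concatenation of the $w_k$ is a.s.\ the itinerary of a unique trajectory $(q(t),v(t))$. Let $t_k$ be the time at which $w_k$ ends, with $t_0=0$, and let $\bar\tau=\bE t_1$. Since $dq\,dv=d\mu\,dt$, Theorem~\ref{thm-renewal}(b) also shows that $\bar\rho\bar\tau=2\pi\mathfrak f$, and that the equilibrium flow is a factor of the suspension over $\sigma$ with roof $t_1$. Explicitly, take $\vartheta\in[0,1]$ and put $u=\vartheta t_1$. Under
\[
d\hat\bP=\bar\tau^{-1}t_1\,d\bP\,d\vartheta,
\]
the table and the trajectory $q(u+\cdot)$ have the equilibrium law, modulo lattice translations.

Flight times depend on both past and future excursions. By Lemma~\ref{lem-code}, the dependence on an excursion $m$ steps away is $O(\theta^m)$.

\begin{lemma} \label{lem-clock}
For each $p<\infty$ there is $\delta>0$ such that $\|t_n-\bar\tau n\|_p\le C_pn^{1-\delta}$.
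\end{lemma}

\begin{proof}
By interpolation, it suffices to take $p=2$. Let $m=[\log^2n]$, and let $f$ be the stationary field with $f(0)=\bE[t_{m+1}-t_m|\omega]-\bar\tau$. Up to errors $O(\theta^m)$, the variable $t_{k+m+1}-t_{k+m}-\bar\tau-f(Z_k)$ is $\cG_{k+2m+1}$-measurable and has zero mean given $\cG_k$. The sum of these variables over $k<n$ is therefore $O(\sqrt{mn})$ in $L^2$. It remains to estimate $\sum_{k<n}f(Z_k)$.

Let $\lambda=1/n$ and $h=(\lambda+I-P)^{-1}f$. The sum equals $\lambda\sum h(Z_k)+h(Z_0)-h(Z_n)$ plus a martingale. By~\eqref{eq-H3}, its norm is at most
\[
C\sqrt n\,\|\nabla_\lambda h\|_2\le C\sqrt n\,\|(\lambda+\nabla^*\nabla)^{-1/2}\rho f\|_2 .
\]

Let $a(y)$ be the $\mu$-integral of the flight time over the scatterers with $[\alpha]=y$. Send from $z$ to $y$ a mass equal to $\rho(z)$ times the expected duration, given $Z_0=z$, of those flights in $w_{m+1}$ that start on these scatterers. The total mass leaving $z$ is $\rho(z)(f(z)+\bar\tau)$. By Theorem~\ref{thm-renewal}(b), the total mass arriving at $y$ is $a(y)$. Routing the mass along lattice paths gives
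\[
\rho f=a-\bar\tau\rho+\nabla^*B,
\]
with $B$ stationary and $|B|\le Cm^3$. The field $a-\bar\tau\rho$ has mean zero. By~\eqref{eq-H4} it has exponentially decaying correlations, and hence a bounded spectral density. So the sum is $O(\sqrt n(m^3+\sqrt{\log n}))$ in $L^2$.
\end{proof}

\subsection{Approximation result}

For $\psi\in\Psi$ and small $s>0$, define
\[
F_\psi^\pm=\int_0^\infty\psi(st)\,e\cdot v(u\pm t)\,dt .
\]
Put $\lambda=\bar\tau s$ and $m=[\log^2s]$. An error of size $\theta^ms^{-C}$ will be called {\em negligible}. Although $F_\psi^+$ is of order $s^{-1/2}$, its conditional mean is of order one, and the next result identifies it.

\begin{thm} \label{thm-approx}
As $s\to0$, $\bE[F_\psi^+|\cG_m]-W_\lambda^\psi(0)\to0$ in $L^4(\bP\times d\vartheta)$.
\end{thm}

\begin{proof}
Write $X_k=e\cdot Z_k$, and $\Delta X_k=X_{k+1}-X_k$, and similarly for other sequences.

\vspace{1ex}\noindent{\em Step 1: an adapted clock.}
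By Lemma~\ref{lem-code}, the variable
\[
\zeta=\sum_{k<0}(\Delta t_k-\bE[\Delta t_k|\cG_0])
\]
is bounded. Put $\tilde t_k=t_k-\zeta\circ\sigma^k$. For $k\ge0$,
\[
\tilde t_k-\tilde t_0=\lim_{j\to\infty}\bigl(\bE[t_k-t_{-j}|\cG_k]-\bE[t_0-t_{-j}|\cG_0]\bigr)
\]
is $\cG_k$-measurable. Moreover $\tilde t_0-u$ is $\cG_m$-measurable up to a negligible error. Hence for $k\ge m$, the weight $a_k=\psi(s(\tilde t_k-u))$ is $\cG_k$-measurable up to a negligible error.

Let $X(t)=\sum_{k\ge0}\Delta X_k1_{\{t>\tilde t_k\}}-\sum_{k<0}\Delta X_k1_{\{t\le\tilde t_k\}}$. The process $e\cdot q(t)-X(t)$ is stationary for the suspension and has all moments. Integrating by parts,
\[
F_\psi^+-\sum_{k\in\Z}a_k\Delta X_k=-\int_0^\infty s\psi'(st)\bigl(e\cdot q(u+t)-X(u+t)\bigr)dt .
\]
Since $\int_0^\infty\psi'=0$, this tends to zero in $L^4$ by the mean ergodic theorem. The terms with $k<m$ contribute $O(sm^2)$. So we may replace $F_\psi^+$ by $\sum_{k\ge m}a_k\Delta X_k$.

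\vspace{1ex}\noindent{\em Step 2: a deterministic clock.}
Let $c_k=a_k-\psi(\lambda k)$. We show that $\bE[\sum_{k\ge m}c_k\Delta X_k|\cG_m]\to0$. By Corollary~\ref{cor-corr}(a), $X_k+Y_k$ is a $\cG_k$-martingale. It therefore suffices to prove that $\sum_{k\ge m}c_k\Delta Y_k\to0$ in $L^4$. After summation by parts, this amounts to $\sum_{k\ge m}Y_{k+1}\Delta c_k\to0$.

The sequence $G_k=\tilde t_k-\tilde t_0-\bar\tau k$ has stationary increments and satisfies the bound of Lemma~\ref{lem-clock}. For $k\ge m$ we have $\tilde t_k-u\ge ck$, so Taylor's formula gives
\[
\Delta c_k=s\psi'(\lambda k)\Delta G_k+O(s^2e^{-csk}k^{1-\delta})\quad\text{in }L^8 .
\]
Since $\|Y_k\|_8\le C_\eps k^\eps$, the error terms contribute $o(1)$. We are left with
\begin{align} \label{eq-I}
s\sum_{k\ge m}\psi'(\lambda k)\Delta I_k,\qquad I_n=\sum_{k<n}Y_{k+1}\Delta G_k .
\end{align}

The sequence $I_n$ is almost additive: after decreasing $\delta$,
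\[
I_{j+n}-I_j-I_n\circ\sigma^j=Y_j\,G_n\circ\sigma^j=O((j+n)^{1-\delta})\quad\text{in }L^4 .
\]
Repeated halving gives $\|I_{nN}-\sum_{j<n}I_N\circ\sigma^{jN}\|_4\le CnN^{1-\delta}$. By the mean ergodic theorem for $\sigma^N$, with $N$ arbitrarily large, $I_n/n$ is a Cauchy sequence in $L^4$. Let $I_\infty$ be its limit. Summation by parts shows that~\eqref{eq-I} converges in $L^4$ to $\bar\tau^{-1}I_\infty\int_0^\infty\psi'=0$.

\vspace{1ex}\noindent{\em Step 3: the Markov property.}
We have
\[
\bE\Bigl[\sum_{k\ge m}\psi(\lambda k)\Delta X_k\Bigm|\cG_m\Bigr]=\sum_{k\ge0}\psi(\lambda(k+m))P^kd(Z_m).
\]
By Corollary~\ref{cor-corr}(b), this is $W_\lambda^\psi(Z_m)+O(m\lambda^{1-\eps})$ in $L^4$. By Theorem~\ref{thm-walk}(a), $W_\lambda^\psi(Z_m)-W_\lambda^\psi(0)=O(m\lambda^{c})$ in $L^4$.
\end{proof}

\subsection{Proof of Theorems~\ref{thm-main} and~\ref{thm-nondeg}}

\paragraph{The diffusion matrix}
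By~\eqref{eq-H3}, the martingale $X_k+Y_k$ has stationary increments with variance $2e\cdot Ke/\bar\rho$, and these have all moments. Let $N(t)$ be the number of excursions completed by time $u+t$. Then $N(t)\le C(1+t)$, and $N(t)/t\to1/\bar\tau$ a.s.

By Corollary~\ref{cor-corr}(a) with $p$ large, $\max_{k\le Ct}(|Y_k|+|w_k|)=o(\sqrt t)$ in $L^4$. By Burkholder's maximal inequality, replacing $N(t)$ by $[t/\bar\tau]$ changes the martingale by $o(\sqrt t)$ in $L^4$. The density of $\hat\bP$ is approximated in $L^2$ by $\cG_k$-measurable functions, and the normalised quadratic variation of the martingale converges to a constant. So passing from $\bP$ to $\hat\bP$ does not change the limiting second moment. Therefore
\[
D=\frac{K_{\rm sym}}{\bar\rho\bar\tau}=\frac{K_{\rm sym}}{2\pi\mathfrak f},
\]
which is positive definite. This holds for every $\nu$. With $\Gamma$ given by~\eqref{eq-Gamma}, Theorem~\ref{thm-nondeg} now follows from Theorem~\ref{thm-walk}(c).

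\paragraph{The tail}
Given $g$ as in Theorem~\ref{thm-main}, put $\psi_1(t)=te^{-t}$ and $\psi_2=(1+\partial)^2g$. Both lie in $\Psi$, and $g=\psi_1*\psi_2$. By stationarity,
\[
\int_0^\infty g(t)s^{-2}\,e\cdot\cC(t/s)e\,dt=\hat\bE[F_{\psi_1}^-F_{\psi_2}^+].
\]

Let $\cW$ be generated by $\omega$ and the $w_k$ with $-m<k\le m$. By Lemma~\ref{lem-code} and integration by parts, the following hold up to negligible errors, for fixed $\vartheta$ and $\omega$. The variable $F^+$ depends only on the $w_k$ with $k>-m$. The variable $F^-$ depends only on those with $k\le m$. Both $t_1$ and $q(u)$ are $\cW$-measurable. The Markov property therefore gives
\[
\hat\bE[F_{\psi_1}^-F_{\psi_2}^+]=\hat\bE\bigl[\bE(F_{\psi_1}^-|\cW)\,\bE(F_{\psi_2}^+|\cW)\bigr]+o(1).
\]

Extend $W_i=W_\lambda^{\psi_i}$ to $\R^2$ by bilinear interpolation. By Theorem~\ref{thm-walk}(a), $W_i(q(u))-W_i(0)\to0$ in $L^2(\hat\bP)$, and $W_i(q(u))$ is $\cW$-measurable up to a negligible error. By Theorem~\ref{thm-approx}, $\bE(F^+_{\psi_i}|\cW)=W_i(q(u))+o(1)$ in $L^2(\hat\bP)$. The proof of that theorem applies equally to the reversed chain. Together with Theorem~\ref{thm-walk}(a), it shows that $\bE(F^-_{\psi_1}|\cW)$ is bounded in $L^2(\hat\bP)$. Hence
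\[
\hat\bE[F_{\psi_1}^-F_{\psi_2}^+]=\hat\bE[F_{\psi_1}^-W_2(q(u))]+o(1).
\]

The right-hand side involves only the table and the billiard trajectory, so we may use time reversal. This preserves the equilibrium law, fixes the table and $q(u)$, and takes $F_{\psi_1}^-$ to $-F_{\psi_1}^+$. Using Theorem~\ref{thm-approx} once more,
\[
\hat\bE[F_{\psi_1}^-F_{\psi_2}^+]=-\hat\bE[F_{\psi_1}^+W_2(q(u))]+o(1)=-\hat\bE[W_1(0)W_2(0)]+o(1).
\]

The law of $\omega$ under $\hat\bP$ has a bounded density with respect to $\PP$. Since $\nabla W_i\to0$, we can replace this density by its average over translates in any fixed box, with error $o(1)$. These averages tend to $1$ in every $L^p$ as the box grows, and $W_1W_2$ is bounded in $L^{q/2}$ with $q>2$. So $\hat\bE[W_1W_2]=\E[W_1W_2]+o(1)$. By Theorem~\ref{thm-walk}(b), this converges to $e\cdot\Gamma e\int_0^\infty g(t)t^{-2}dt$. As $e$ is arbitrary and $\cC(t)$ is symmetric, Theorem~\ref{thm-main} follows. \qed

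\subsection{Open problems}
\label{sec-open}

Our argument sees only low frequencies, and it uses no mixing of the flow in the time direction. Removing the smoothing presumably requires estimates of the type in~\cite{BDL} on a nonperiodic table.

\begin{problem}
Prove that $t^2\cC(t)\to-\Gamma$ pointwise.
\end{problem}

For Poisson scatterers, the uniform bounds in Theorem~\ref{thm-renewal} fail because of long flights and narrow gaps.

\begin{problem}
Establish the tail $t^{-d/2-1}$ for Poisson scatterers, and for $d\ge3$.
\end{problem}

\appendix

\section{Accessibility of the magnets}
\label{sec-access}

In this appendix we prove Proposition~\ref{prop-magnet}. On a compact table it would follow from mixing. Here we do not assume even recurrence. Instead, we show that every wave front eventually hits some scatterer perpendicularly, after which part of it retraces its path.

By Lemma~\ref{lem-convex}(c) and the Borel--Cantelli lemma, a.e.\ $x$ satisfies
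\begin{align} \label{eq-BC}
b(T^nx)\ge n^{-4}\quad\text{for all large }n .
\end{align}
By Lemma~\ref{lem-convex}(c), (B3) and time reversal, we can fix $l_0$ so that in every $M_\alpha$ a set of positive measure has $|W^u(x)|>2l_0$. As in the proof of Proposition~\ref{prop-decomp}, a.e.\ point of a u-curve lies in an $n$-component with image longer than $\delta_0$ for infinitely many $n$.

We use Lenci's local ergodic theorem~\cite[Section~4]{Lenci03}, which does not require recurrence (see~\cite[Section~2]{Lenci06}). It states that, given a conull set, almost any two points of $M_\alpha$ are joined by a finite chain of local stable and unstable manifolds whose intersections lie in that set. By~\eqref{eq-BC} and (B3), a typical local stable manifold is eventually mapped into a homogeneous one. The visibility graph of the scatterers is connected, so we obtain:

\begin{itemize}
\item[(B4)] If a $T$-invariant set coincides mod $0$ with a union of curves $W^s(x)$, and also with a union of curves $W^u(x)$, then it is null or conull.
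\end{itemize}

\begin{lemma} \label{lem-shadow}
For a.e.\ $x$ the following holds. Let $W$ be a u-curve meeting $W^s(x)$ at $x'$, and let $\eps>0$. For all large $n$, some subarc $V\ni x'$ of $W$ has a regular image $T^nV$ that is $\eps$-close to $W^u(T^nx)$.
\end{lemma}

\begin{proof}
By~\eqref{eq-BC}, $b(T^kx')\ge\frac12k^{-4}$ for large $k$. By (B1), $r_m(x')\ge cm^{-4}$ for large $m$, while $|T^mx-T^mx'|\le C\Lambda^{-m}$. Fix such an $m$. For a.e.\ $x$, the point $T^mx$ is a density point, on its unstable manifold, of the set of points whose stable manifolds extend $cm^{-4}$ on both sides. Near $T^mx$, these stable manifolds cross the image of the $m$-component of $x'$.

The components of $W^u(T^mx)$ containing $T^mx$ shrink to that point, and their images are the curves $W^u(T^nx)$. By distortion, for large $n$ the images of the points just described are $\eps'$-dense in $W^u(T^nx)$, for any given $\eps'$. Choose finitely many of them, including $T^nx$, and apply Lemma~\ref{lem-convex}(a) to their consecutive partners on $T^mW$.
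\end{proof}

Let $\cN=\{\varphi=0\}$. A u-curve {\em turns} if it has a subarc with a regular image crossing $\cN$. Let $\varrho(x)$ be the length of the shorter of the two parts into which $\cN$ cuts $W^u(x)$, with $\varrho(x)=0$ if there is no crossing.

\begin{lemma} \label{lem-turn}
In every table, every u-curve turns. Moreover there is $\eps_0>0$ such that for a.e.\ $x$, $\varrho(T^nx)\ge\eps_0$ for infinitely many $n>0$.
\end{lemma}

\begin{proof}
Consider pairs $(\cT,\mathcal E)$ consisting of a table and a nonempty set of its scatterers, with the following property. Each $\alpha\in\mathcal E$ carries a u-curve of length $\delta_0$ that does not turn, and all regular images of its subarcs that are longer than $\delta_0$ lie in $M_{\mathcal E}=\bigcup_{\alpha\in\mathcal E}M_\alpha$.

If some u-curve does not turn, then such a pair exists: let $\mathcal E$ consist of all scatterers carrying a nonturning curve of length $\delta_0$. The space of such pairs, rooted at some $\alpha\in\mathcal E$ and taken modulo translations, is compact for local convergence. This is because crossing $\cN$, and having a long regular image on a given scatterer, are open conditions.

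The number of elements of $\mathcal E$ in a ball $B_R$ is $O(R^2)$. So there are radii $R_j$ with $|\mathcal E\cap B_{R_j+j}|/|\mathcal E\cap B_{R_j-j}|\to1$. Choose the root uniformly in $\mathcal E\cap B_{R_j}$ and let $\mathsf Q$ be a weak limit. Then $\mathsf Q$ satisfies the mass transport principle: for any translation invariant rule of transport between elements of $\mathcal E$, the root sends and receives the same expected mass.

Consequently the first return map to $M_{\mathcal E}$, followed by rerooting, is an injection that preserves the finite measure $d\mathsf Q\,d\mu|_{M_{\rm root}}$ where it is defined. Apply Poincar\'e recurrence. For $\mathsf Q$-a.e.\ pair, a.e.\ orbit visits a given equivariantly defined subset of $M_{\mathcal E}$ infinitely often in the future if and only if it does so in the past.

First apply this to $M_{\mathcal E}$ itself. The points that visit it infinitely often in the future form an invariant union of stable manifolds. This union has positive measure, since it contains a.e.\ point of a nonturning curve. The corresponding set for the past is a union of unstable manifolds. By (B4), both are conull, so the return map is defined a.e.

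Next, $\{\varrho>0\}$ has positive measure in each $M_\alpha$. Indeed, $T$ maps small arcs of $\cN$ to u-curves, so by (B3) a positive measure set of stable manifolds crosses $\cN\cap M_\alpha$. Now apply $\iota$. Hence the invariant sets
\[
G^\pm=\bigl\{x:\limsup_{n\to\pm\infty}(\varrho1_{M_{\mathcal E}})(T^nx)>0\bigr\}
\]
have positive measure and coincide mod $0$. The set $G^-$ is a union of unstable manifolds. By Lemma~\ref{lem-shadow}, $G^+$ is a union of stable manifolds mod $0$. So $G^+$ is conull by (B4). Applying Lemma~\ref{lem-shadow} to a typical point whose stable manifold meets a nonturning curve gives a contradiction.

So every u-curve turns. By compactness, every u-curve of length at least $\delta_0$ has a subarc of length at least $c$ with a regular image, at a time $n\le C$, that extends a distance $\eps_0$ on both sides of $\cN$. The last assertion follows from distortion and the conditional Borel--Cantelli lemma on $W^u(x)$.
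\end{proof}

Say that $W$ {\em accumulates} on $\gamma$ if, for every $\eps>0$, some subarc of $W$ has a regular image that is $\eps$-close to $\gamma$.

\begin{lemma} \label{lem-accum}
In every table, for a.e.\ $y$, every u-curve accumulates on $W^u(y)$.
\end{lemma}

\begin{proof}
Fix a u-curve $W$. Let $B$ be the union of the stable manifolds that meet regular images of subarcs of $W$. Then $\mu(B)>0$ and $TB\subset B$. We claim that $W$ accumulates on $W^u(\iota x)=\iota W^s(x)$ for a.e.\ $x\in B$.

Choose typical points $x_1,\dots,x_m$, in order along $W^s(x)$, that are $\eps$-dense in it. Let $\eps'\ll\eps_0$. By Lemmas~\ref{lem-shadow} and~\ref{lem-turn}, there are arbitrarily large $n$ with $\varrho(T^nx)\ge\eps_0$ for which the following curves are all $\eps'$-close to $W^u(T^nx)$: a regular image $U$ of a subarc of $W$, and subarcs $U_i\subset W^u(T^nx_i)$.

The curve $W^u(T^nx)$ crosses its mirror image under $\iota$ at a point of $\cN$. So $U$ meets each $\iota U_i\subset W^s(T^{-n}\iota x_i)$ at a point $y_i$, and the $y_i$ are within $C\eps'$ of each other. They have the same symbols up to time $n$, because the $\iota x_i$ lie on one unstable manifold. Also
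\[
|T^ky_i-T^{k-n}\iota x_i|\le C\Lambda^{-k}.
\]
For small $\eps$, consecutive points $T^ky_i$ are therefore within $\delta_0$ when $k_1\le k\le n$, where $k_1$ is a constant. For $k<k_1$, the same follows inductively from (B1) and Lemma~\ref{lem-convex}(a), if $\eps'$ is small. By Lemma~\ref{lem-convex}(a), $T^n$ is regular on the arc of $U$ spanned by the $y_i$. Its image is $C(\eps+\Lambda^{-n})$-close to $W^u(\iota x)$. This proves the claim.

Such images cross $W^s(\iota x)$, so $\iota x\in B$. Thus $\iota B=B$ mod $0$. Now $\iota B$ is a backward invariant union of unstable manifolds. So $B$ is invariant mod $0$, and it is conull by (B4). Hence $W$ accumulates on $W^u(y)$ for a.e.\ $y$.

The curves on which $W$ accumulates form a closed set in the Hausdorff metric. This set therefore contains the support of the distribution of $W^u(y)$ under $\mu$, which does not depend on $W$.
\end{proof}

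\begin{proof}[Proof of Proposition~\ref{prop-magnet}]
Given a table rooted at a scatterer $\alpha$, choose $y\in M_\alpha$ as in Lemma~\ref{lem-accum} with $|W^u(y)|>2l_0$. Let $\gamma\subset W^u(y)$ have length $l_0$. In the coordinates $(r,\varphi)$, it is a u-curve for every rooted table.

Each u-curve $W$ of length $l_1$ within $D_0$ of $\alpha$ has a compact subarc with a regular image $\eta$-close to $\gamma$. This persists under small changes of $W$ and of the finitely many scatterers involved. The curves $W$ form a compact set. So the conclusion of the proposition holds with this $\gamma$, and with uniform constants, on a neighbourhood of the rooted table determined by a bounded window.

The space of rooted tables is compact, so finitely many such neighbourhoods cover it. Let $\gamma_z$ be the curve attached to the first one containing the table rooted at $\beta(z)$.
\end{proof}

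\end{document}
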